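\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\MTS}{\mathbf{MTS}}
\newcommand{\bD}{\boldsymbol{\Delta}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\sq}{\mathrm{sq}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\title{Koszul duality for rational Cherednik algebras}
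\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that category $\cO$ of a rational Cherednik algebra is standard Koszul and balanced, for every finite complex reflection group and every complex parameter. In particular, the Koszul and Ringel dualities commute for this category. We also prove that the Jantzen filtration of every standard module is its radical filtration. The argument is uniform in the group and uses no geometry beyond vector bundles on the projective line.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

A positively graded quasi-hereditary algebra $A$ has a Ringel dual $R(A)$ and a Yoneda algebra $E(A)$. Continuing \cite{MO}, Mazorchuk found a condition under which the two constructions are compatible. If $A$ is \emph{balanced}, meaning that its standard and costandard modules have linear tilting (co)resolutions, then $A$ is Koszul and $R(E(A))\cong E(R(A))$. This is proved in \cite{Ma1} and extended to standardly stratified algebras in \cite{Ma2}. These results take the grading as given. For the categories of Lie theory the main difficulty is to produce it, and this is usually done by means of perverse sheaves \cite{BGS} or Soergel bimodules \cite{EW}.

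The subject of this paper is category $\cO$ for the rational Cherednik algebra of a complex reflection group $W$, see \cite{EG,GGOR}. It is a highest weight cover of the module category of the Hecke algebra of $W$. For $W=G(\ell,1,n)$ its Koszulity was conjectured by Chuang and Miyachi \cite{CM}. That conjecture follows from \cite{SVV} and the comparison with affine Lie algebras in \cite{RSVV,Lo}, see also \cite{We}. Jantzen filtrations for $q$-Schur algebras were determined by Shan \cite{Sh}, using \cite{BB}. These proofs depend on geometric models specific to the infinite series. As far as we know, Koszulity and the Jantzen conjecture have been open for general $W$, already for Coxeter groups such as $E_8$ and $H_4$. We prove the following (the terminology is recalled in Section~\ref{s2}):

\begin{theorem}\label{thm1}
Let $W$ be a finite complex reflection group, $c$ an arbitrary complex parameter, and $A$ the basic algebra of category $\cO$ for the rational Cherednik algebra $H_{1,c}$. Then $A$ has a positive grading with the following properties:
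\begin{enumerate}[(i)]
\item\label{thm1-1} The algebra $A$ is standard Koszul, and hence Koszul.
\item\label{thm1-2} The Jantzen, radical and grading filtrations of every standard module coincide.
\item\label{thm1-3} The algebra $A$ is balanced.
\item\label{thm1-4} The algebras $R(A)$ and $E(A)$ are balanced, and there is an isomorphism $R(E(A))\cong E(R(A))$ of graded quasi-hereditary algebras.
\end{enumerate}
\end{theorem}

The starting point is the Dunkl--de Rham complex \cite{DO}, whose Laplacian is central, as in Kostant's work \cite{Ko}. For unitary modules this gives a Hodge decomposition \cite{Ci,HW}, but simple modules need not be unitary. Our main observation is that they become unitary once the generators are allowed to depend linearly on a point of $\C^2$. This is proved one Euler eigenspace at a time, by the elementary Lemma~\ref{lem5}. It is an algebraic counterpart of the principle of Schmid and Vilonen that Hodge theory governs the signature of invariant forms \cite{SV,DV}.

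We then use the gluing construction of MacPherson and Vilonen \cite{MV} to lift all of $\cO$ to Simpson's mixed twistor structures \cite{Si}. Weights provide the grading, as in \cite{BGS}. A second application of Lemma~\ref{lem5} gives Hodge--Riemann relations for the Jantzen filtration, in the spirit of \cite{EW,Wi}. Finally, we compare two gradings on the Ringel dual of a standardly stratified deformation of $A$. We do not obtain a combinatorial formula for the graded multiplicities.

Section~\ref{s2} contains the preliminaries. The grading is constructed in Section~\ref{s3}, and Jantzen filtrations are treated in Section~\ref{s4}. Theorem~\ref{thm1} is proved in Section~\ref{s5} and illustrated in Section~\ref{s6}.

\section{Rational Cherednik algebras}\label{s2}

We work over $\C$. A finite dimensional $\Z$-graded algebra $A$ is \emph{positively graded} if $A_i=0$ for $i<0$ and $A_0$ is semisimple. Suppose that $A$ is also quasi-hereditary. We grade its simple, standard, costandard and indecomposable projective, injective and tilting modules so that simple modules lie in degree zero and the canonical maps have degree zero. A resolution (coresolution) by such modules is \emph{linear} if all summands of its $i$-th term are shifted $i$ degrees up (down).

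The algebra $A$ is \emph{standard Koszul} if standard modules have linear projective resolutions and costandard modules have linear injective coresolutions. Then $A$ is Koszul by \cite[Theorem~1]{ADL}. It is \emph{balanced} if standard modules have linear tilting coresolutions and costandard modules have linear tilting resolutions.

Let $W\subset GL(V)$ be a finite complex reflection group, $S$ its set of reflections, $\Lambda$ its set of irreducible representations, and $c:S\to\C$ a class function. Fix an invariant inner product on $V$, an orthonormal basis $y_i$ of $V$ and the dual basis $x_i$ of $V^*$. The algebra $H_{t,c}$ is the quotient of $T(V\oplus V^*)\rtimes W$ by the relations
\begin{equation}\label{eq1}
[x,x']=[y,y']=0,\qquad
[y,x]=t\langle y,x\rangle-\sum_{s\in S}c(s)\langle y,x-sx\rangle s,
\end{equation}
where $x,x'\in V^*$ and $y,y'\in V$. The element $\eu=\sum_i x_iy_i-\sum_s c(s)s$ commutes with $W$ and satisfies $[\eu,x]=tx$ and $[\eu,y]=-ty$. Let $\kappa_\mu$ be the scalar by which $\sum_s c(s)s$ acts on $\mu\in\Lambda$.

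The category $\cO_c$ consists of the finitely generated $H_{1,c}$-modules on which $V$ acts locally nilpotently. By \cite{GGOR} it is a highest weight category with weight set $\Lambda$, where $\lambda>\mu$ if $\kappa_\lambda-\kappa_\mu\in\Z_{>0}$. The standard module $\Delta(\lambda)=S(V^*)\otimes\lambda$ is free over $S(V^*)$, and the costandard module $\nabla(\lambda)$ is cofree over $S(V)$.

Fix a large integer $m$ and put $D=\C[\tau]/(\tau^m)$. The $D$-algebra $H_{1+\tau,c}\cong H_{1,c/(1+\tau)}$ gives in the same way a highest weight category $\tO_c$ over $D$, see \cite{GGOR,Ro}. Its standard and costandard modules are denoted by $\widetilde\Delta(\lambda)$ and $\widetilde\nabla(\lambda)$. Let $\varphi:\widetilde\Delta(\lambda)\to\widetilde\nabla(\lambda)$ be a map which is bijective on lowest weight spaces. The \emph{Jantzen filtration} of $\Delta(\lambda)$ is formed by the reductions modulo $\tau$ of the submodules $\varphi^{-1}(\tau^k\widetilde\nabla(\lambda))$. Its $k$-th term does not depend on $m\geq k$.

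The category $\tO_c$ decomposes according to the eigenvalues of $\eu$ modulo $\Z$. Fix one summand, with eigenvalues in $a+\Z_{\geq0}$. Its objects are the modules $M=\bigoplus_{n\geq0}M_n$ such that $\dim M_n<\infty$ and the operator
\[
\nu=\eu-a-n(1+\tau)
\]
is nilpotent on $M_n$. The operator $\nu$ commutes with all generators. We call $n$ the \emph{height}, reserving the word degree for the grading to be constructed. Put
\[
\omega(\mu,n)=a+n+\kappa_\mu .
\]
The pair $(\mu,n)$ is \emph{resonant} if $\omega(\mu,n)=0$. In this case we write $n=n_\mu$; it is the lowest height occurring in $\Delta(\mu)$.

Let $\varepsilon_i$ and $\iota_i$ denote multiplication by $x_i$ and contraction with $y_i$ on $\bigwedge V^*$. On the spaces
\[
C^i=C^i_{\mu,n}(M)=\Hom_W\bigl(\mu,\,M_{n-i}\otimes\textstyle\bigwedge^iV^*\bigr)
\]
we have differentials $d=\sum_i y_i\otimes\varepsilon_i$ and $\delta=\sum_i x_i\otimes\iota_i$, which satisfy
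\begin{equation}\label{eq2}
d\delta+\delta d=\sum_i x_iy_i\otimes1+\sum_{i,j}[y_i,x_j]\otimes\varepsilon_i\iota_j .
\end{equation}
A reflection $s$ has only one eigenvalue different from $1$. Hence the operator $\sum_{i,j}\langle y_i,x_j-sx_j\rangle\varepsilon_i\iota_j$ equals $1-s$ on $\bigwedge V^*$, and \eqref{eq1} gives
\begin{equation}\label{eq3}
d\delta+\delta d=\Omega,\qquad\text{where }\ \Omega=\omega(\mu,n)+n\tau+\nu .
\end{equation}

Let $\tO_N$ be the category of \emph{modules of height $N$}. These are collections $M_0,\dots,M_N$ as above, where $V^*$ does not act on $M_N$ and each relation is imposed wherever it is defined. We put $\tO_{-1}=0$. For $M\in\tO_{N-1}$ the spaces $C^i=C^i_{\mu,N}(M)$ are defined for $i\geq1$, and \eqref{eq3} holds on them for $i\geq2$. Consequently the operator $\Omega-\delta d$ on $C^1$ induces a natural map
\[
\theta:Q_\mu(M)\to K_\mu(M),\qquad Q_\mu(M)=C^1/\delta C^2,\quad K_\mu(M)=\ker(d:C^1\to C^2).
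\]

\begin{lemma}\label{lem2}
The category $\tO_N$ is equivalent to the category of objects $M\in\tO_{N-1}$ endowed, for each resonant $(\mu,N)$, with a factorization $Q_\mu(M)\to X_\mu\to K_\mu(M)$ of $\theta$ through a finitely generated $D$-module.
\end{lemma}

\begin{proof}
Write $M_N=\bigoplus_\mu\mu\otimes X_\mu$. The actions of $V^*$ and $V$ between heights $N-1$ and $N$ are given by maps $\delta:C^1\to X_\mu$ and $d:X_\mu\to C^1$. By \eqref{eq2}, the relations \eqref{eq1} say that $\delta^2=0$, $d^2=0$, and $d\delta=\Omega-\delta d$ on $C^1$. Thus we have a factorization of $\theta$ for every $\mu$.

It remains to impose that $\delta d-\omega(\mu,N)$ is nilpotent on $X_\mu$. We have $(\Omega-\delta d)^2=\Omega(\Omega-\delta d)$ on $C^1$, so in the resonant case this is automatic. Otherwise $\Omega$ is invertible and $\theta$ is bijective. The condition then holds precisely when both maps in the factorization are bijective.
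\end{proof}

In particular, our summand of $\tO_c$ is equivalent to $\tO_N$ as soon as $N$ is at least as large as all $n_\mu$.

\section{Twistor theory for category $\cO$}\label{s3}

Let $z=(u,v)$ be homogeneous coordinates on $\PP$, and put $o=(1,1)$. We identify a vector space with the corresponding trivial bundle, and write $X(k)$ for the $k$-th Serre twist of $X$. A map $f:X\to Y(k)$ is a family $f(z)$ of maps between fibers, homogeneous of degree $k$ in $z$. A bundle is \emph{pure of weight $k$} if it is a direct sum of copies of $\C(k)$.

A \emph{mixed twistor structure} is a bundle $X$ with a finite increasing filtration by subbundles $X^{\leq k}$ such that $\gr^kX$ is pure of weight $k$. By \cite[Section~1]{Si} these form a rigid abelian tensor category $\MTS$. Kernels and cokernels in it are those of sheaves, and all morphisms are strict. Let $\Gr X$ be the graded vector space whose component of degree $k$ is $H^0(\PP,(\gr^{-k}X)(k))$. Thus degree is minus weight.

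\begin{lemma}\label{lem3}
There is an isomorphism of tensor functors $X_o\cong\Gr X$ which splits the weight filtration.
\end{lemma}

\begin{proof}
Let $p$ be the point $v=0$. The subsheaf $X'=\sum_kX^{\leq k}(-kp)$ of the sheaf of rational sections of $X$ is an iterated extension of trivial bundles, hence is trivial. Therefore $X_o=X'_o\cong H^0(\PP,X')\cong X'_p$. The last space is the direct sum of the images of the sheaves $X^{\leq k}(-kp)$, and these images are the components of $\Gr X$. The construction commutes with tensor products.
\end{proof}

The antilinear map $\jmath(u,v)=(\bar v,-\bar u)$ commutes with $SU(2)$. For a homogeneous polynomial $f(z)$ whose coefficients are maps between Hilbert spaces, put $f^\sharp(z)=f(\jmath z)^*$. For instance,
\[
(uf_1+vf_2)^\sharp=vf_1^*-uf_2^* .
\]
Scalar quadratic forms with $f^\sharp=-f$ constitute the three dimensional real representation of $SU(2)$. So each of them is conjugate to $ruv$ for some $r\geq0$. An example of such a form is
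\[
\hat\zeta=(\operatorname{Re}\zeta)\,uv+\tfrac{\sqrt{-1}}{2}(\operatorname{Im}\zeta)(u^2+v^2),\qquad\zeta\in\C .
\]
Note that $\hat\zeta(o)=\zeta$. Write $c=c_1+\sqrt{-1}\,c_2$ with $c_k(s^{-1})=\overline{c_k(s)}$, and put $\hat c=c_1uv+\frac{\sqrt{-1}}{2}c_2(u^2+v^2)$. The elements $\sum_sc_k(s)s$ are self-adjoint, so $\sum_s\hat c(s)s$ acts on $\mu$ by $\hat\kappa_\mu$.

A \emph{twistor module} of height $N$ is a collection of bundles $M_0,\dots,M_N$ with an action of $W$ and operators
\[
x:M_n\to M_{n+1}(1),\qquad y:M_n\to M_{n-1}(1),\qquad\tau:M_n\to M_n(2).
\]
We require that $\tau$ is central, that $\tau^m=0$, and that the relations of $H_{uv+\tau,\hat c}$ hold wherever they are defined. We put $\nu=\eu-\hat a-n(uv+\tau)$ on $M_n$. Then \eqref{eq3} holds with $\hat\omega(\mu,n)$ in place of $\omega(\mu,n)$. We now have two complexes of sheaves,
\[
C_\delta:\ \dots\to C^2(-2)\to C^1(-1)\to C^0,\qquad
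C_d:\ C^0\to C^1(1)\to C^2(2)\to\dots,
\]
and $\theta$ maps a quotient $Q_\mu$ of $C^1(-1)$ to a subsheaf $K_\mu$ of $C^1(1)$.

A twistor module is \emph{harmonic} if $\tau=\nu=0$ and the bundles $M_n$ are trivial and admit constant $W$-invariant inner products for which $y_i=x_i^\sharp$. A constant submodule of a harmonic module is stable under the coefficients of the $x_i$ and their adjoints. It is therefore harmonic and a direct summand.

A \emph{mixed module} is a twistor module $M$ with a finite filtration by submodules $M^{\leq k}$ such that each $(\gr^kM)(-k)$ is harmonic, and $\tau$ and $\nu$ map $M^{\leq k}$ to $M^{\leq k-2}(2)$. Mixed modules of height $N$ form a category $\cT_N$. By the previous paragraph it is abelian, with kernels and cokernels computed in $\MTS$. It is closed under tensoring with objects of $\MTS$, and $M\mapsto M_o$ is an exact functor $\cT_N\to\tO_N$. The operator $\tau$ makes each $M_n$ a module over the algebra $\cD=\bigoplus_{0\leq i<m}\C(-2i)$ in $\MTS$. Put
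\[
M^{\mathrm{res}}=\bigoplus_{n_\mu\leq N}\Hom_W(\mu,M_{n_\mu}).
\]

\begin{theorem}\label{thm4}
There are an algebra $\cA$ in $\MTS$ and equivalences $\cT_N\cong\cA\text{-}\mathrm{mod}$ and $\tO_N\cong\cA_o\text{-}\mathrm{mod}$. Both are given by $M\mapsto M^{\mathrm{res}}$, and they commute with taking fibers at $o$. The $D$-algebra $\cA_o=\Gr\cA$ is positively graded, with $\tau$ of degree two.
\end{theorem}

The proof requires several lemmata. The first of them is the only source of positivity in the paper.

Let $r\geq0$. A \emph{Hilbert complex} is a finite dimensional graded Hilbert space $\bigoplus_{i\geq0}C^i$ with maps $\delta_1,\delta_2:C^i\to C^{i-1}$ such that $\delta=u\delta_1+v\delta_2$ and $d=\delta^\sharp$ satisfy $\delta^2=0$ and $d\delta+\delta d=ruv$. With $\square_k=\delta_k\delta_k^*+\delta_k^*\delta_k$, the last equation means
\begin{equation}\label{eq4}
\square_1-\square_2=r,\qquad\delta_1^*\delta_2+\delta_2\delta_1^*=0 .
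\end{equation}
A \emph{truncated} Hilbert complex has terms $C^i$ only for $i\geq1$, and \eqref{eq4} is required only for $i\geq2$.

The basic examples, which we call \emph{blocks}, are spanned by pairwise orthogonal vectors
\[
p,\quad\delta_1p,\quad\delta_2p,\quad\delta_1\delta_2p=-\delta_2\delta_1p
\]
of squared lengths $1$, $\beta+r$, $\beta$, $\beta(\beta+r)$, where $\beta\geq0$. A block is a \emph{square} if $\beta>0$, a \emph{segment} if $\beta=0<r$, and a \emph{point} if $\beta=r=0$.

\begin{lemma}\label{lem5}
\begin{enumerate}[(i)]
\item Every Hilbert complex is an orthogonal sum of blocks.
\item Every truncated Hilbert complex extends to a Hilbert complex with no points in position zero.
\end{enumerate}
If $\delta_1$ and $\delta_2$ are homogeneous for an additional orthogonal grading, then the blocks and the extension can be chosen graded.
\end{lemma}

\begin{proof}
Take a unit vector $p$ in the highest position $i$ with $C^i\neq0$. It is killed by $\delta_1^*$ and $\delta_2^*$. If \eqref{eq4} holds in position $i$, choose $p$ to be an eigenvector of $\square_2$, with eigenvalue $\beta\geq0$. Then
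\[
\delta_1^*\delta_1p=(\beta+r)p,\qquad\delta_2^*\delta_2p=\beta p,\qquad\delta_1^*\delta_2p=\delta_2^*\delta_1p=0 .
\]
If \eqref{eq4} also holds in position $i-1$, we further get
\[
\delta_1^*\delta_1\delta_2p=(\beta+r)\delta_2p,\qquad\delta_2^*\delta_1\delta_2p=-\beta\delta_1p .
\]
So $p$ generates a block stable under all four operators, except in two cases in which the complex is truncated. If $i=2$ and $\beta>0$, it generates a square without its last vector. If $i=1$ and $r>0$, it spans a segment without its last vector. In both cases we adjoin the missing vector in position zero.

Now pass to the orthogonal complement and repeat. In the graded case $\square_2$ has degree zero, so $p$ can be chosen homogeneous.
\end{proof}

\begin{corollary}\label{cor6}
Every harmonic module of height $N-1$ extends to one of height $N$. If $M$ is harmonic of height $N$ and $C=C_{\mu,N}(M)$, then the following holds.
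\begin{enumerate}[(i)]
\item\label{cor6-1} If $(\mu,N)$ is not resonant, there is an open cover $\PP=U_\delta\cup U_d$, independent of $M$, such that $C_\delta$ is exact on $U_\delta$, $C_d$ is exact on $U_d$, and $U_\delta\cap U_d=\{\hat\omega(\mu,N)\neq0\}$.
\item\label{cor6-2} If $(\mu,N)$ is resonant, then $C=\cH\oplus C_\sq$, where $\cH$ is the common kernel of the coefficients of $d$ and $\delta$, and $C_\sq$ is the sum of their images. For each $z\neq0$ the space $C_\sq$ is free over the exterior algebra on $d(z)$ and $\delta(z)$. In particular,
\begin{equation}\label{eq5}
Q_\mu=C^0_\sq\oplus\cH^1(-1),\qquad K_\mu=C^0_\sq\oplus\cH^1(1),\qquad\theta=\mathrm{id}\oplus0 .
\end{equation}
\end{enumerate}
\end{corollary}

\begin{proof}
For each $\mu$, rotate the coordinates by $SU(2)$ so that $\hat\omega(\mu,N)=ruv$. A harmonic module of height $N-1$ then gives a truncated Hilbert complex. Extend it, and take $C^0$ as the multiplicity space of $\mu$ in height $N$. The relations hold as in Lemma~\ref{lem2}, and \eqref{eq4} in position zero says that $\nu=0$.

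On a square, $C_\delta$ and $C_d$ are Koszul complexes of $(u,v)$, so they are exact at every point. In particular, $d(z)\delta(z)\neq0$ there, which gives freeness when $r=0$. On a segment, $C_\delta$ is exact for $u\neq0$ and $C_d$ is exact for $v\neq0$. Points occur only for $r=0$, and they span $\cH$.
\end{proof}

For $M\in\cT_{N-1}$ and $(\mu,N)$ resonant, we omit $\mu$ from the notation and define
\begin{align*}
Q(M)^{\leq k}&=\text{the image in $Q(M)$ of }\ker\bigl(Q(M^{\leq k+1})\xrightarrow{\ \theta\ }K(\gr^{k+1}M)\bigr),\\
K(M)^{\leq k}&=\theta Q(M^{\leq k})+K(M^{\leq k-1}).
\end{align*}

\begin{lemma}\label{lem7}
These filtrations make $Q$ and $K$ into functors $\cT_{N-1}\to\MTS$, and $\theta$ into a morphism between them. Both functors commute with taking fibers at $o$ and with tensoring by objects of $\MTS$.
\end{lemma}

\begin{proof}
For pure $M$, we get mixed twistor structures by \eqref{eq5}. In general we use induction on the number of weights.

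Let $k$ be the highest weight of $M$ and $M'=M^{\leq k-1}$. There is an exact sequence
\[
H_2(C_\delta(\gr^kM))\to Q(M')\to Q(M)\to Q(\gr^kM)\to0,
\]
whose first term is pure of weight $k-2$. The image of this term is killed by $\theta$, since $K(M')\to K(M)$ is injective. Hence it lies in $Q(M')^{\leq k-2}$. So the first map is a morphism in $\MTS$, and its cokernel $Q'$ is an object of $\MTS$ with weights at most $k-1$.

For $l\leq k-2$ we have $Q(M)^{\leq l}=Q'^{\leq l}$. By \eqref{eq5}, the sheaf $\gr^{k-1}Q(M)$ is an extension of $\cH^1(k-1)$ by $\gr^{k-1}Q'$, and $\gr^kQ(M)=C^0_\sq(k)$. Thus $Q(M)\in\MTS$.

Next let $k$ be the lowest weight of $M$, and put $M'=M^{\leq k}$ and $M''=M/M'$. There is an exact sequence
\begin{equation}\label{eq6}
0\to K(M')\to K(M)\to K(M'')\to H^2(C_d(M')),
\end{equation}
whose last term is pure of weight $k+2$. The last map kills $\theta Q(M'')$, since $Q(M)\to Q(M'')$ is surjective. Hence it kills $K(M'')^{\leq k+1}$ and is a morphism in $\MTS$. Let $K''$ be its kernel.

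We have $K(M)^{\leq k}=C^0_\sq(k)$, and for $l>k$ the sheaf $K(M)^{\leq l}$ is the preimage of $K''^{\leq l}$. So $\gr^{k+1}K(M)$ is an extension of $\gr^{k+1}K''$ by $\cH^1(k+1)$, and $K(M)\in\MTS$. The five lemma applied to \eqref{eq6} shows that $K$ commutes with taking fibers. For $Q$ this is clear.

We check that $\theta$ preserves weights. Locally, a section of $Q(M)^{\leq k}$ is represented by some $f\in C^1(M^{\leq k+1})$. By \eqref{eq5}, after changing $f$ by a $\delta$-boundary we may assume that its image in $C^1(\gr^{k+1}M)$ lies in $\cH^1$. Then $df\in C^2(M^{\leq k})$ and
\[
\theta f=(N\tau+\nu)f-\delta df\equiv-\delta df\pmod{C^1(M^{\leq k-1})}.
\]
So the image of $\theta f$ in $K(\gr^kM)$ has no component in $\cH^1$, and hence lies in the image of $\theta$. This means that $\theta f\in K(M)^{\leq k}$.

Finally, for $X\in\MTS$ the evident isomorphisms of sheaves $Q(M)\otimes X\to Q(M\otimes X)$ and $K(M)\otimes X\to K(M\otimes X)$ preserve the filtrations. By strictness they are isomorphisms in $\MTS$.
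\end{proof}

\begin{lemma}\label{lem8}
The category $\cT_N$ is equivalent to the category of objects $M\in\cT_{N-1}$ endowed, for each resonant $(\mu,N)$, with a factorization $Q_\mu(M)\to X_\mu\to K_\mu(M)$ of $\theta$ in the category of $\cD$-modules in $\MTS$.
\end{lemma}

\begin{proof}
Let such data be given. If $(\mu,N)$ is not resonant, then $\theta$ is invertible on $U_\delta\cap U_d$. Define $X_\mu$ by gluing $Q_\mu(M)|_{U_\delta}$ and $K_\mu(M)|_{U_d}$ along $\theta$. Then $\theta$ factors through $X_\mu$ on all of $\PP$. As in Lemma~\ref{lem2}, we obtain a twistor module with $M_N=\bigoplus_\mu\mu\otimes X_\mu$. We have to show that it is mixed.

In the nonresonant case $X_\mu$ is an exact functor of $M$ by Corollary~\ref{cor6}\eqref{cor6-1}, and on harmonic modules it gives their harmonic extension. So the submodules $M^{\leq k}$ induce a filtration of the required kind. The operators $\tau$ and $\nu$ on $X_\mu$ are induced from $M$, and hence lower it by two.

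In the resonant case $\delta$ and $d$ preserve the filtrations, and induce a factorization
\[
Q(\gr^kM)\to\gr^kX_\mu\to K(\gr^kM)
\]
of $\theta$. By the definition of the filtrations, the first map kills $\ker\theta$ and the second lands in the image of $\theta$. By \eqref{eq5}, the bundle $\gr^kX_\mu$ is then the direct sum of $C^0_\sq(k)$ and a pure bundle on which $d$ vanishes. The latter contributes points in position zero, so we get a harmonic extension.

It remains to see that $\delta d=N\tau+\nu$ lowers the filtration of $X_\mu$ by two. This operator factors through the map $K(M)\to Q(M)(2)$ induced by the identity of $C^1$. That map sends $\theta f$, for $f\in Q(M^{\leq k})$, to $(N\tau+\nu)f$, which lies in $Q(M)^{\leq k-2}(2)$. It sends $K(M^{\leq k-1})$ to the same subsheaf, because $\theta=-\delta d$ kills $d$-cocycles of $\gr^{k-1}M$.

Conversely, let $M\in\cT_N$ and $X_\mu=\Hom_W(\mu,M_N)$. In the nonresonant case the exactness in Corollary~\ref{cor6}\eqref{cor6-1} passes from $\gr M$ to each $M^{\leq k}$. So $X_\mu$ and its filtration are the ones constructed above. In the resonant case \eqref{eq5}, applied to each $\gr^kM$, shows that the maps $Q_\mu\to X_\mu\to K_\mu$ preserve weights. The two constructions are functorial and mutually inverse.
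\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm4}.]
We construct the equivalences by induction on $N$, compatibly with tensoring by objects of $\MTS$. Let $\cA'$ be the algebra for $N-1$. For resonant $(\mu,N)$ consider the right module $Y_\mu=Q_\mu(\cA')$ and the left module $Z_\mu=K_\mu(\cA'^*)^*$. The functor $Q_\mu$ is right exact and $K_\mu$ is left exact. Apply them, respectively, to the exact sequences
\[
\cA'\otimes\cA'\otimes M\to\cA'\otimes M\to M\to0,\qquad
0\to M\to\cA'^*\otimes M\to\cA'^*\otimes\cA'^*\otimes M .
\]
By Lemma~\ref{lem7}, this identifies $Q_\mu$ with $Y_\mu\otimes_{\cA'}-$ and $K_\mu$ with the internal $\Hom_{\cA'}(Z_\mu,-)$. The morphism $\theta$ becomes a bimodule map $Z_\mu\otimes_{\cD}Y_\mu\to\cA'$.

Put $Y=\bigoplus_\mu Y_\mu$ and $Z=\bigoplus_\mu Z_\mu$. The data in Lemma~\ref{lem8} are now precisely the modules over
\[
\cA=\begin{pmatrix}\cA'&Z\\ Y&\ \bigl(\bigoplus_\mu\cD\bigr)\oplus(Y\otimes_{\cA'}Z)\end{pmatrix}.
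\]
The same construction applied to Lemma~\ref{lem2} describes $\tO_N$. Every step commutes with taking fibers at $o$, so the algebra obtained there is $\cA_o$. Lemma~\ref{lem3} makes it a graded algebra, with $\tau$ of degree two.

The weight filtration of a mixed module consists of submodules. Hence $\cA^{\leq0}$ is a left ideal containing the unit, and $\cA_o$ is nonnegatively graded. Modules over its degree zero part are the $\cA$-modules which are pure of weight zero. These are the harmonic modules, and they form a semisimple category.
\end{proof}

The next statement is a form of Deligne's weight argument \cite{De}.

\begin{proposition}\label{prop9}
Let $(\mu,n)$ be resonant, $n\leq N$, and $M\in\cT_N$.
\begin{enumerate}[(i)]
\item The weight spectral sequences of $C_d(M)$ and $C_\delta(M)$ degenerate at $E_2$. The sheaves $H^i(C_d(M))$ and $H_i(C_\delta(M))$ are naturally objects of $\MTS$, and their formation commutes with taking fibers.
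\item If $M$ is harmonic, they are pure of weights $i$ and $-i$, respectively.
\item Short exact sequences in $\cT_N$ give long exact sequences in $\MTS$.
\end{enumerate}
\end{proposition}

\begin{proof}
Place $C_\delta$ in nonpositive cohomological positions, so that both complexes can be treated together. By Corollary~\ref{cor6}\eqref{cor6-2}, the sheaf $H^i(\gr^kM)$ is pure of weight $k+i$. The first differential maps it to $H^{i+1}(\gr^{k-1}M)$, which has the same weight. Hence the terms of $E_2$ are pure. All later differentials go to bundles of smaller weight and therefore vanish.

Declare the image of $H^i(M^{\leq k})$ to be the part of $H^i(M)$ of weight at most $k+i$. This gives an object of $\MTS$. All cohomology sheaves are locally free, so they commute with taking fibers.

A short exact sequence $0\to M'\to M\to M''\to0$ splits after applying $\gr^k$. So the connecting map sends $H^i(M''^{\leq k})$ into the image of $H^{i+1}(M'^{\leq k-1})$, and thus preserves weights.
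\end{proof}

\section{Jantzen filtrations of standard modules}\label{s4}

From now on $N\geq n_\mu$ for all resonant $\mu$, and $m>N+2$. Fix a resonant $\lambda$. Using Lemma~\ref{lem8}, define $\bD\in\cT_N$ as follows. It is zero in heights below $n_\lambda$, it equals $\cD\otimes\lambda$ in height $n_\lambda$, and in all greater heights we take $X_\mu=Q_\mu$. Exactness of the Koszul complex of $S(V^*)$ shows that $\bD_o=\widetilde\Delta(\lambda)$. On $\bD$ we have $\nu=-n_\lambda\tau$.

Put $G=\Gr\bD=\bigoplus_{k\geq0}G^k$. By Lemma~\ref{lem3} we identify $G$ with $\widetilde\Delta(\lambda)$. In particular, $G$ is a free graded $D$-module.

\begin{theorem}\label{thm10}
The $k$-th term of the Jantzen filtration of $\Delta(\lambda)=G/\tau G$ is the sum of its components of degree at least $k$.
\end{theorem}

Each $G^k$ is a harmonic module, whose operators we denote by $x^{(0)}(z)$ and $y^{(0)}(z)$. For any $M\in\cT_N$, the bundle $M^{\leq k}/M^{\leq k-2}$ splits uniquely as $\gr^kM\oplus\gr^{k-1}M$, because $\C(-1)$ has no cohomology. The off-diagonal components of $x$ and $y$ are constant maps $\gr^kM\to(\gr^{k-1}M)(1)$. They define operators $x^{(1)}$ and $y^{(1)}$ of degree one on $\Gr M$. Under the identification $M_o=\Gr M$ we have
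\[
x(o)=x^{(0)}(o)+x^{(1)}+(\text{terms of degree at least two}),
\]
and similarly for $y$, $d$ and $\delta$.

\begin{lemma}\label{lem11}
Let $(\mu,n)$ be resonant, with $r=n-n_\lambda>0$. Let $\pi$ be the projection of $C_{\mu,n}(G)=\cH\oplus C_\sq$ onto $\cH$, and define operators on $\cH$ by $\partial=\pi\delta^{(1)}$ and $\partial'=\pi d^{(1)}$. Then $(\cH,\partial)$ is an exact complex, and
\begin{equation}\label{eq7}
\partial'\partial+\partial\partial'=r\tau .
\end{equation}
\end{lemma}

\begin{proof}
The complex $(\cH,\partial)$ is the first page of the weight spectral sequence of $C_\delta(\bD)$. The fiber of $C_\delta(\bD)$ at $o$ is exact, so the first claim follows from Proposition~\ref{prop9}.

For the second claim we work at $o$, where $d\delta+\delta d=r\tau$. Let $h\in\cH$, and put $f=(1-\pi)\delta^{(1)}h$ and $f'=(1-\pi)d^{(1)}h$. The degree one parts of the relations between $d$ and $\delta$ give
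\[
\delta^{(0)}f=0,\qquad d^{(0)}f'=0,\qquad d^{(0)}f+\delta^{(0)}f'=0 .
\]
The module $C_\sq$ is free, hence injective, over the exterior algebra on $d^{(0)}$ and $\delta^{(0)}$. Therefore $f=\delta^{(0)}g$ and $f'=d^{(0)}g$ for some $g$. It follows that
\[
\pi\bigl(d^{(1)}f+\delta^{(1)}f'\bigr)=-\pi\bigl(\delta^{(0)}d^{(1)}+d^{(0)}\delta^{(1)}\bigr)g=0 .
\]
The degree two part of $d\delta+\delta d=r\tau$ gives $\pi(d^{(1)}\delta^{(1)}+\delta^{(1)}d^{(1)})h=r\tau h$. Subtracting the two equalities, we obtain \eqref{eq7}.
\end{proof}

Next we describe the map $\varphi$ by a sesquilinear form. For $M\in\cT_N$ let $M^\sharp$ be the bundle whose fiber at $z$ is the space of antilinear functionals on the fiber of $M$ at $\jmath z$. Give it the dual filtration and the dual action of $W$. Let $x_i$, $y_i$ and $\tau$ act on it by
\[
-y_i^\sharp,\qquad x_i^\sharp,\qquad-\tau^\sharp,
\]
where again $f^\sharp(z)=f(\jmath z)^*$. The relations hold because $(uv)^\sharp=-uv$ and $\hat c(s)^\sharp=-\hat c(s^{-1})$. Harmonic modules are self-dual, and $\nu$ is replaced by $-\nu^\sharp$. Thus $M^\sharp\in\cT_N$.

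We identify $\C(k)^\sharp$ with $\C(-k)$ by the pairing $g(z)\overline{f(\jmath z)}$ of homogeneous functions. With this convention, $\sharp$ takes a constant map between pure bundles to its adjoint.

The module $\bD^\sharp(2-2m)$ is isomorphic to $\cD\otimes\lambda$ in height $n_\lambda$. In greater heights its fiber satisfies $X_\mu=K_\mu$, so this fiber is $\widetilde\nabla(\lambda)$. By Lemma~\ref{lem8} and the definition of $\bD$, the isomorphism in height $n_\lambda$ extends to a morphism $\varphi:\bD\to\bD^\sharp(2-2m)$. Its fiber at $o$, which equals $\Gr\varphi$, defines the Jantzen filtration.

For $e\in G^k$ and $e'\in G^l$ with $k+l\leq2m-2$, put
\[
b(e,e')=\bigl\langle\varphi(\tau^{m-1-(k+l)/2}e),\,e'\bigr\rangle
\]
if $k+l$ is even, and $b(e,e')=0$ otherwise. Our choice of $m$ ensures that only such degrees occur below. We normalize $\varphi$ so that $b$ is an inner product on $\lambda\subset G^0$. The form $b$ is $W$-invariant, and different heights are orthogonal. Since $\varphi$ is a morphism, we have
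\begin{gather}
b(\tau e,e')=b(e,e')=-b(e,\tau e'),\label{eq8}\\
\begin{aligned}
b\bigl(y_i^{(k)}(z)e,e'\bigr)&=b\bigl(e,x_i^{(k)}(\jmath z)e'\bigr),\\
b\bigl(x_i^{(k)}(z)e,e'\bigr)&=-b\bigl(e,y_i^{(k)}(\jmath z)e'\bigr)
\end{aligned}\label{eq9}
\end{gather}
for $k=0,1$. For $k=1$ the operators do not depend on $z$.

\begin{lemma}[Hodge--Riemann relations]\label{lem12}
There are harmonic submodules $P^k\subset G^k$, $0\leq k\leq N$, such that $G=\bigoplus_kD\otimes P^k$, the form $b$ is an inner product on each $P^k$, and $b(P^k,P^l)=0$ for $k\neq l$.
\end{lemma}

\begin{proof}
We construct $P=\bigoplus_kP^k$ by induction on the height, starting with $P^0=\lambda$ in height $n_\lambda$. Assume that this is done in heights less than $n$.

By \eqref{eq9} for $k=0$, the inner product $b$ makes each $P^k$ harmonic. Extend it to height $n$ with no points in position zero. By Corollary~\ref{cor6} this extension is functorial: it is glued from $Q_\mu$ and $K_\mu$ in the nonresonant case, and it is the image of $\theta$ in the resonant case. Hence these extensions freely generate, over $D$, the part of $G_n$ spanned by the images of the operators $x^{(0)}(z)$.

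On this part, \eqref{eq9} determines $b$ from its values in lower heights. So $b$ agrees with the inner products of the extensions, and different $P^k$ remain orthogonal. The rest of $G_n$ is the sum of the spaces $\mu\otimes\cH^0$ for resonant $(\mu,n)$. By \eqref{eq9} it is orthogonal, on both sides, to the part just treated.

Fix such a $\mu$ and use the notation of Lemma~\ref{lem11}. The form $b$ extends to $C_{\mu,n}(G)$, and \eqref{eq9} shows that $\cH$ and $C_\sq$ are orthogonal. Thus
\begin{equation}\label{eq10}
b(\partial'e,e')=b(e,\partial e'),\qquad b(\partial e,e')=-b(e,\partial'e')\qquad(e,e'\in\cH).
\end{equation}
For $i\geq1$ we have $\cH^i=D\otimes F^i$, where $F^i=\cH^i\cap C^i(P)$. The form $b$ makes $F^i$ a graded Hilbert space.

Consider $\partial$ and $\partial'$ between positive positions. Being of degree one, they have components $\tau^lf$, where $f$ is an operator of degree $1-2l$ on $F$. By \eqref{eq10}, the adjoint of such an $f$ occurs, up to sign, as a component of the other operator. Therefore $l\leq1$. Using \eqref{eq8} for the signs, we get
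\begin{equation}\label{eq11}
\partial=\partial_1+\tau\partial_2,\qquad\partial'=\tau\partial_1^*-\partial_2^*,
\end{equation}
where $\partial_1$ and $\partial_2$ have degrees $1$ and $-1$.

Now $\partial^2=0$ and \eqref{eq7} say exactly that $(F,\partial_1,\partial_2)$ is a truncated Hilbert complex with $r>0$, evaluated at $(u,v)=(1,\tau)$. By Lemma~\ref{lem5} it extends by a graded Hilbert space $F^0$. The extension consists of squares and segments, so $(D\otimes F,\partial)$ is exact. Comparing with Lemma~\ref{lem11}, we obtain
\[
\cH^0=\cH^1/\partial\cH^2=D\otimes F^0 .
\]
Since $\partial'$ on $\cH^0$ is determined by \eqref{eq7}, the formulae \eqref{eq11} hold in all positions.

The space $F^0$ is spanned by vectors $\partial_1e$, where $e\in F^1$ and $\partial_2e=0$. For $f\in F^0$ and such an $e$, we have
\[
b(f,\partial_1e)=b(f,\partial e)=b(\tau\partial_1^*f-\partial_2^*f,\,e)=\langle f,\partial_1e\rangle-\langle f,\partial_2e\rangle=\langle f,\partial_1e\rangle .
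\]
So $b$ is the inner product of $F^0$, and we add $\mu\otimes F^0$ to $P$. Each step increases the highest degree occurring in $P$ by at most one. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm10}.]
Choose a homogeneous orthonormal basis of $P$. It is a $D$-basis of $\widetilde\Delta(\lambda)$. By Lemma~\ref{lem12}, the matrix of $\varphi$ with respect to this basis and the dual basis of $\widetilde\nabla(\lambda)$ is diagonal, with entry $\pm\tau^k$ at each basis vector of degree $k$. The claim follows.
\end{proof}

\section{Proof of the main result}\label{s5}

Apply Theorem~\ref{thm4} to each summand of $\tO_c$. Cutting down by an idempotent of degree zero, we obtain a positive grading on the basic algebra $\widetilde A$ of $\tO_c$, and hence on $A=\widetilde A/\tau\widetilde A$.

\begin{proposition}\label{prop13}
The algebra $A$ is standard Koszul.
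\end{proposition}

\begin{proof}
We may work with one summand and with the algebra $\bar\cA=\cA/\tau\cA$, whose modules are the mixed modules with $\tau=0$. By the proof of Theorem~\ref{thm4}, each simple module $L$ is the fiber of a harmonic module $\mathcal L$. Every $\bar\cA$-module $M$ embeds into $\bar\cA^*\otimes M$. So $\mathcal L$ has a coresolution $\mathcal I^\bullet$ by mixed modules whose fibers form a graded injective coresolution of $L$.

Let $(\mu,n)$ be resonant. Injective objects of $\cO_c$ have costandard filtrations, so $C_d$ has no higher cohomology on them. Proposition~\ref{prop9} now gives an isomorphism in $\MTS$
\[
H^i(C_d(\mathcal L))\cong H^i\bigl(H^0(C_d(\mathcal I^\bullet))\bigr).
\]
The fiber of $H^0(C_d(M))$ is the space of singular vectors of type $\mu$ in $M_o$. As a graded space it is $\Hom(\Delta(\mu),M_o)$. So the fiber of the right hand side is the graded space $\Ext^i(\Delta(\mu),L)$. The left hand side is pure of weight $i$, and hence this space is concentrated in degree $-i$. This means that the minimal projective resolution of $\Delta(\mu)$ is linear.

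Similarly, resolve $\mathcal L$ by modules of the form $\bar\cA\otimes M$. Projective objects of $\cO_c$ are free over $S(V^*)$, and the fiber of $H_0(C_\delta(M))$ is $\Hom(M_o,\nabla(\mu))^*$. Therefore $\Ext^i(L,\nabla(\mu))^*$ is the fiber of $H_i(C_\delta(\mathcal L))$, and is concentrated in degree $i$. So the minimal injective coresolution of $\nabla(\mu)$ is linear.
\end{proof}

Let $\widetilde T=\bigoplus_\lambda\widetilde T(\lambda)$ be the characteristic tilting module of $\tO_c$, and put $\widetilde B=\End(\widetilde T)$. For tilting theory over $D$ we refer to \cite[Section~4]{Ro}. Reduction modulo $\tau$ gives the characteristic tilting module $T$ of $A$ and the algebra $B=\End(T)$. The standard and costandard $B$-modules are
\begin{equation}\label{eq12}
\Delta_B(\mu)=\Hom(\Delta(\mu),T),\qquad\nabla_B(\mu)=\Hom(T,\nabla(\mu))^* .
\end{equation}
The next lemma is the Ringel duality of \cite[Section~4]{GGOR}. We recall the argument in order to keep track of $\tau$.

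\begin{lemma}\label{lem14}
For some parameter $c'$, the $D$-algebra $\widetilde B$ is the basic algebra of the highest weight category $\tO_{c'}$.
\end{lemma}

\begin{proof}
Put $H=H_{1+\tau,c}$. The assignment $x\mapsto x$, $y\mapsto-y$, $w\mapsto w^{-1}$ identifies $H^{\mathrm{op}}$ with $H_{1+\tau,c'}$ for a suitable $c':S\to\C$. By the Koszul resolution, the duality $\mathrm{RHom}_H(-,H)[\dim V]$ on perfect complexes sends standard modules to standard modules. It therefore gives a $D$-linear exact antiequivalence between the categories of modules with standard filtrations. It sends the Ext-injective objects, which are the tilting modules, to the projective ones.
\end{proof}

Thus $\widetilde B$ has two gradings in which $\tau$ has degree two. The first, $\gamma$, is induced by the graded lift of $\widetilde T$. The second, $\gamma'$, is the positive grading constructed above for the parameter $c'$.

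\begin{proposition}\label{prop15}
The gradings $\gamma$ and $\gamma'$ on $B$ agree up to an automorphism fixing the primitive idempotents. The algebra $A$ is balanced.
\end{proposition}

\begin{proof}
We may assume that the idempotents corresponding to the $\widetilde T(\lambda)$ are homogeneous for both gradings. Then $\gamma$ and $\gamma'$ are cocharacters of the algebraic group of automorphisms of $\widetilde B$ which fix these idempotents and preserve $\C\tau$. Maximal tori of this group are conjugate. After conjugating $\gamma'$, we may therefore assume that $\widetilde B$ is bigraded by $(\gamma,\gamma')$.

Tilting $\widetilde B$-modules are built by universal extensions, so they admit bigraded lifts. Moreover, a graded lift of an indecomposable module is unique up to isomorphism and shift. Hence the grading of the tilting $\widetilde B$-module $\widetilde T$ refines to a bigrading. We normalize it so that each $\widetilde\Delta(\lambda)\subset\widetilde T(\lambda)$ is generated in bidegree zero. Then the grading of $\widetilde A=\End_{\widetilde B}(\widetilde T)$ is refined to a bigrading as well.

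Record bidegree $(i,i+e)$ by the monomial $q^iw^e$, so that $\tau$ corresponds to $q^2$. Consider the following unitriangular matrices of bigraded multiplicities, with entries in $\Z[q^{\pm1},w^{\pm1}]$:
\begin{gather*}
\mathsf M_{\lambda\mu}=[\Delta(\lambda):L(\mu)],\qquad\mathsf M'_{\lambda\mu}=[\nabla(\lambda):L(\mu)],\\
\mathsf U_{\lambda\mu}=(T(\lambda):\Delta(\mu)),\qquad\mathsf U'_{\lambda\mu}=(T(\lambda):\nabla(\mu)).
\end{gather*}
We have $\mathsf{UM}=\mathsf U'\mathsf M'$. By \eqref{eq12}, the matrices $\mathsf U'$ and $\mathsf U$ also give the composition multiplicities of the standard and the costandard $B$-modules, respectively.

The map $\tau^{-k}\varphi$ identifies the $k$-th Jantzen layer of a standard module with a subquotient of the corresponding costandard module. These subquotients are the layers of a filtration. By Theorem~\ref{thm10}, a composition factor of bidegree $(i,i+e)$ lies in the layer $k=i$ in the case of $A$, and in the layer $k=i+e$ in the case of $B$. Hence
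\[
\mathsf M'=\sigma\mathsf M,\qquad\mathsf U=\sigma'\mathsf U',
\]
where $\sigma$ and $\sigma'$ are the ring involutions given by
\[
\sigma(q)=\sigma'(q)=q^{-1},\qquad\sigma(w)=w,\qquad\sigma'(w)=q^{-2}w .
\]
Put $\mathsf Z=\mathsf M'\mathsf M^{-1}=\mathsf U'^{-1}\mathsf U$. Then $\sigma\mathsf Z=\mathsf Z^{-1}=\sigma'\mathsf Z$. So $\mathsf Z$ is fixed by $\sigma\sigma'$, which fixes $q$ and sends $w$ to $q^2w$. A Laurent polynomial with this property does not involve $w$. Thus $\mathsf Z$ does not involve $w$.

Fix $\lambda$. For $\mu<\lambda$ the equality $\mathsf U=\mathsf U'\mathsf Z$ reads
\[
\mathsf U_{\lambda\mu}-\mathsf U'_{\lambda\mu}=\sum_{\mu<\rho\leq\lambda}\mathsf U'_{\lambda\rho}\mathsf Z_{\rho\mu}.
\]
Since $\gamma'$ is positive, all monomials $q^iw^e$ in $\mathsf U'_{\lambda\mu}$ have $i+e>0$, and all those in $\mathsf U_{\lambda\mu}$ have $i+e<0$. So there is no cancellation on the left. By descending induction on $\mu$, neither $\mathsf U$ nor $\mathsf U'$ involves $w$. By BGG reciprocity the bigraded character of $B$ does not involve $w$ either. This says that $\gamma=\gamma'$ on $B$.

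By Proposition~\ref{prop13} for $c'$, the modules \eqref{eq12} now have linear projective resolutions and linear injective coresolutions, respectively, with respect to $\gamma$. Under the functors $\Hom(-,T)$ and $\Hom(T,-)^*$, these correspond to the minimal tilting coresolution of $\Delta(\mu)$ and the minimal tilting resolution of $\nabla(\mu)$. Hence $A$ is balanced.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}.]
Statement \eqref{thm1-1} is Proposition~\ref{prop13} together with \cite[Theorem~1]{ADL}. In particular, $A$ is generated in degrees zero and one. So the grading filtration of a standard module is its radical filtration, and Theorem~\ref{thm10} gives \eqref{thm1-2}. Statement \eqref{thm1-3} is Proposition~\ref{prop15}. Finally, \eqref{thm1-4} holds for every balanced quasi-hereditary algebra by \cite[Theorem~1]{Ma1}.
\end{proof}

\section{Examples}\label{s6}

\begin{example}
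{\rm
Let $\dim V=1$ and assume that all $\kappa_\mu$ are real. The module $\Delta(\lambda)$ has a basis $e_0,e_1,\dots$, and $xy$ acts on $e_n$ by a real number $\omega_n$. Up to the first positive $n$ with $\omega_n=0$, the harmonic structure is given by
\begin{align*}
xe_{n-1}&=\sqrt{\omega_n}\,u\,e_n,&ye_n&=\sqrt{\omega_n}\,v\,e_{n-1}&&\text{if }\omega_n>0,\\
xe_{n-1}&=\sqrt{-\omega_n}\,v\,e_n,&ye_n&=-\sqrt{-\omega_n}\,u\,e_{n-1}&&\text{if }\omega_n<0.
\end{align*}
The second line is what accommodates nonunitary simple modules. At a positive $n$ with $\omega_n=0$, the next line bundle is the previous one twisted by $\C(-1)$. So the degree increases by one exactly where a new Jantzen layer begins.
}
\end{example}

\begin{example}
{\rm
Let $J^k(\lambda)$ denote the $k$-th Jantzen layer of $\Delta(\lambda)$. Taking graded Euler characteristics in Theorem~\ref{thm1}, we see that the matrices
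\[
\Bigl(\sum_k[J^k(\lambda):L(\mu)]\,q^k\Bigr)_{\lambda,\mu}\quad\text{and}\quad
\Bigl(\sum_i(-q)^i\dim\Ext^i(L(\lambda),\nabla(\mu))\Bigr)_{\lambda,\mu}
\]
are mutually inverse. The dimension in the second matrix is the multiplicity of $\mu$ in $\mathrm{Tor}_i^{S(V^*)}(\C,L(\lambda))$. Thus, for all $W$ and $c$, the Jantzen multiplicities and the equivariant Betti numbers of the simple modules determine each other.
}
\end{example}

\begin{example}
{\rm
The Hecke algebra of $W$, at any invertible complex values of its parameters, has dimension $|W|$, see \cite{Et}. By \cite[Section~5]{GGOR} it is therefore opposite to the endomorphism algebra of a projective object of some $\cO_c$. Choose a graded lift of this object generated in degree zero. Theorem~\ref{thm1} then shows that the Hecke algebra of every complex reflection group is positively graded and has a balanced quasi-hereditary cover.
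}
\end{example}

\end{document}
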